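\documentclass[11pt,fleqn]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\esslim}{ess\,lim}

\begin{document}
\title[Sharp stability for finite-entropy solutions]{Sharp $L^2$ stability and recovery sequences for finite-entropy solutions of Burgers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded weak solutions of $\partial_tu+\partial_xf(u)=0$, with $f$ uniformly convex, whose entropy productions are signed measures. Contreras Hip and Lamy showed that entropic shocks are $L^2$ stable in this class, up to a shift and to an error proportional to the positive part of $\mu=\partial_t(u^2/2)+\partial_xq(u)$. We obtain their estimate with the optimal constant, which does not depend on the flux. We then pass from shocks to arbitrary bounded data and remove the shift: the entropy solution $\bar u$ with the same initial datum as $u$ satisfies
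\begin{align*}
\int_0^t\!\!\int_\R|u-\bar u|^2\,dx\,d\tau\le C\,t\,\mu_+((0,t)\times\R).
\end{align*}
Earlier bounds on this distance involved a fractional power of $\mu_+$. Finally, we prove for all finite-entropy solutions the $\Gamma$-convergence upper bound that motivated these questions. The common tool is a construction of backward characteristics that do not travel along entropic shocks, and of forward characteristics that do not travel along non-entropic ones.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about bounded weak solutions, admissible or not, of
\begin{align}\label{eq:scl}
\partial_tu+\partial_xf(u)=0,\qquad 0<t<T,\ x\in\R,
\end{align}
where $f\in C^3(\R)$ and $f''\ge\alpha>0$. The model case is Burgers' equation, $f(u)=u^2/2$. A convex $C^2$ function $\eta$ and a primitive $q$ of $\eta'f'$ define an entropy production $\mu_\eta=\partial_t\eta(u)+\partial_xq(u)$. Entropy solutions are those for which every $\mu_\eta$ is nonpositive, and they are determined by their initial data. Unless stated otherwise we use the quadratic entropy:
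\begin{align*}
\eta(v)=\frac{v^2}{2},\qquad q'(v)=vf'(v),\qquad \mu=\partial_t\eta(u)+\partial_xq(u).
\end{align*}

\subsection*{Finite-entropy solutions}
A bounded weak solution is a \emph{finite-entropy solution} if each of its entropy productions is a signed Radon measure on $(0,T)\times\R$, finite on bounded sets. This class comes from large deviation theory \cite{varadhan,mariani,BBMN}, where one meets the functionals
\begin{align}\label{eq:Ee}
E_\e(v)=\frac1\e\int_0^T\!\!\int_\R g^2\,dx\,dt,
\qquad \partial_tv+\partial_xf(v)-\e\partial_x^2v=\partial_xg.
\end{align}
Here $E_\e(v)=+\infty$ if no such $g\in L^2$ exists. As $\e\to0$, these functionals are expected to $\Gamma$-converge to a multiple of the total mass of $\mu_+$. The lower bound is known. The upper bound has been proved for $BV$ solutions \cite{poliakovsky}, and for solutions whose regions of positive and negative entropy production are suitably separated \cite{BBMN}. The concentration of $\mu$ on countably many curves was established in \cite{marconi} (see also \cite{AMT}), but to our knowledge the general upper bound has remained open.

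With this problem in view, Contreras Hip and Lamy \cite{CL} asked for a \emph{homogeneous} estimate of the distance from $u$ to an entropy solution in terms of $\mu_+$. For general data, the available estimate was that of Lamy and Otto \cite{LO}, which controls a local $L^1$ distance by the power $1/64$ of the mass of $\mu_+$. In \cite{CL} a linear estimate is proved near a shock, up to a shift. We give the optimal form of that result, prove a linear estimate for all bounded data, and settle the upper bound for \eqref{eq:Ee}.

\subsection*{Traces and characteristics}
We use the following consequences of Vasseur's trace theorem \cite{vasseur}, which applies to finite-entropy solutions through their kinetic formulation \cite{DOW03}; see \cite[\S1]{CL}. The map $t\mapsto u(t,\cdot)$ is continuous from $[0,T]$ to $L^1_{loc}(\R)$, and we write $u_0=u(0,\cdot)$. Along any Lipschitz path $\gamma\colon[a,b]\to\R$, with $[a,b]\subset[0,T]$, there are traces $u_\pm(t)$ such that
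\begin{align}\label{eq:ST}
\esslim_{y\to0^+}\int_a^b|u(t,\gamma(t)\pm y)-u_\pm(t)|\,dt=0.
\end{align}
Let $\sigma(v,v')=(f(v)-f(v'))/(v-v')$, with $\sigma(v,v)=f'(v)$. The path $\gamma$ is a \emph{generalized characteristic} if $\gamma'=\sigma(u_-,u_+)$ a.e. We call such a characteristic \emph{compressive} if $u_-\ge u_+$ a.e., and \emph{expansive} if $u_-\le u_+$ a.e.

Throughout, $I$ is a nondegenerate compact interval containing the values of $u$, and
\begin{align*}
&M=\max_If'',\qquad S=\max_I|f'|,\\
&A_{R,t}=\{(\tau,\xi)\colon 0<\tau<t,\ |\xi|\le R+S(t-\tau)\}.
\end{align*}

\subsection*{Optimal stability of shocks}
Let $u_0^{shock}=u_\ell\mathbf 1_{x<0}+u_r\mathbf 1_{x>0}$, where $u_\ell>u_r$ belong to $I$.

\begin{theorem}\label{t:shock}
For every finite-entropy solution $u$ of \eqref{eq:scl} there is a Lipschitz path $\gamma\colon[0,T]\to\R$ with $\gamma(0)=0$ such that, for all $t\in(0,T]$ and $R>0$,
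\begin{align}\label{eq:shock}
&\int_{-R}^R|u(t,x)-u_0^{shock}(x-\gamma(t))|^2dx\\
&\qquad\le\int_{-R-St}^{R+St}|u_0-u_0^{shock}|^2dx+2\mu_+(A_{R,t}).\nonumber
\end{align}
The speed of this path satisfies
\begin{align}\label{eq:drift}
&\frac{\alpha(u_\ell-u_r)}{3M^2}\int_0^t\big(\gamma'-\sigma(u_\ell,u_r)\big)^2d\tau\\
&\qquad\le\int_{-2St}^{2St}|u_0-u_0^{shock}|^2dx+2\mu_+(A_{St,t}).\nonumber
\end{align}
\end{theorem}

For entropy solutions, \eqref{eq:shock} is due to Leger \cite{leger}; see also \cite{LV}. In \cite[Theorem~1.1]{CL} the factor $2$ is replaced by $CM^3/\alpha^3$, and a pointwise trace property is assumed. That assumption was removed by Contreras Hip, Lamy and Marconi \cite{CLM}, who constructed generalized characteristics from a Lagrangian representation of $u$. Their theorem gives no sign for $u_+-u_-$, and the constant is unchanged.

\begin{remark}
The factor $2$ is optimal for every flux. Take an entropy solution that contains a shock and equals $u_\ell$ outside a bounded set, and reverse it by $(t,x)\mapsto(T-t,-x)$. The result $v$ has $\mu\ge0$, $\mu\neq0$, and $\int(v-u_\ell)^2dx$ increases by exactly twice the mass of $\mu$. Place this perturbation far to the left of the shock $(u_\ell,u_r)$. For $t=T$ and large $R$, the best shift then gives equality in \eqref{eq:shock}.
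\end{remark}

The new ingredient is Proposition~\ref{p:char}: from every point one can draw a compressive characteristic forward in time, and an expansive one backward in time. For entropy solutions this belongs to Dafermos' theory of characteristics \cite[Chapters~10--11]{dafermos}. A compressive characteristic never meets the unfavorable case of the dissipation estimate in \cite{CL}, which is the source of the factor $M^3/\alpha^3$. Our construction is independent of \cite{CLM}. It relies on the Hamilton--Jacobi approach to small entropy production of De Lellis, Otto and Westdickenberg \cite{DOW04}, quantified in \cite{LO}.

\subsection*{Stability of entropy solutions with bounded initial data}
Our main stability result needs neither a shift nor any regularity of the datum.

\begin{theorem}\label{t:ent}
Let $u$ be a finite-entropy solution of \eqref{eq:scl} and $\bar u$ the entropy solution with initial datum $u_0$. For all $t\in(0,T]$ and $R>0$,
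\begin{align}
\iint_{A_{R,t}}|u-\bar u|^2\,d\xi\,d\tau&\le12\,\frac M\alpha\int_{A_{R,t}}(t-\tau)\,\mu_+(d\tau,d\xi),\label{eq:L2}\\
\int_{-R}^R|u(t,x)-\bar u(t,x)|\,dx&\le22\sqrt{\frac M\alpha\,(R+St)\,\mu_+(A_{R,t})}.\label{eq:L1}
\end{align}
\end{theorem}

Estimate \eqref{eq:L2} is linear in $\mu_+$ and invariant under dilations of $(t,x)$, as requested in \cite{CL}. By comparison, \cite[Theorem~1.2]{CL} applies to entropy solutions with $BV$ data, and its bound involves their variation.

\begin{remark}
Both powers of $\mu_+$ are optimal, as Burgers' equation with $I=[-1,1]$ and small $a>0$ shows. For $u=a\operatorname{sign}x$ and $R\ge at$, the two integrals in \eqref{eq:L2} equal $a^3t^2/3$. For \eqref{eq:L1} take $R=t=T=1$. Let $u$ be $a$-periodic in $x$ and equal to $a\operatorname{sign}(x)\mathbf 1_{|x|<a\tau/2}$ for $|x|<a/2$. Then $\bar u=0$ and $|u(1,\cdot)|=a$, while $\mu_+(A_{1,1})$ is of order $a^2$.
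\end{remark}

\subsection*{The upper bound}

\begin{theorem}\label{t:gamma}
Let $u$ be a finite-entropy solution of \eqref{eq:scl} such that $\|\mu_+\|:=\mu_+((0,T)\times\R)$ is finite. There are uniformly bounded functions $u_\e$ such that $u_\e\to u$ in $L^1_{loc}([0,T]\times\R)$, $u_\e(0,\cdot)\to u_0$ in $L^1_{loc}(\R)$, and
\begin{align*}
E_\e(u_\e)\le4\|\mu_+\|\qquad\text{for every }\e>0.
\end{align*}
\end{theorem}

\begin{remark}\label{r:liminf}
The constant $4$ matches the lower bound of \cite{BBMN,poliakovsky}. Indeed \eqref{eq:Ee} gives
\begin{align*}
\partial_t\eta(v)+\partial_xq(v)-\e\partial_x^2\eta(v)-\partial_x(vg)
=-\e(\partial_xv)^2-g\,\partial_xv\le\frac{g^2}{4\e},
\end{align*}
so $\liminf E_\e(u_\e)\ge4\|\mu_+\|$ for any uniformly bounded $u_\e\to u$. Along such sequences, the $\Gamma$-limit of $E_\e$ is therefore $4\|\mu_+\|$ on finite-entropy solutions. We do not treat the variable diffusion and mobility coefficients or the nonconvex fluxes allowed in \cite{BBMN}, and we make no claim about particle systems.
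\end{remark}

To prove Theorem~\ref{t:gamma}, we follow expansive characteristics backward from finitely many points and force the viscous equation only along the resulting forest. Paying for a non-entropic shock with a reversed viscous profile is a standard device \cite{varadhan,BBMN}. Describing a deviation by a network of curves along which the action is lowered is an idea from the work of Das, Dauvergne and Vir\'ag \cite{DDV} and Das and Tsai \cite{DT} on the directed landscape. Here the network is extracted from an arbitrary finite-entropy solution.

\subsection*{Outline}
Section~\ref{s:char} constructs the characteristics. Section~\ref{s:shock} contains the proof of Theorem~\ref{t:shock} and an extension to several shocks, which is used in Section~\ref{s:ent} to prove Theorem~\ref{t:ent}. Section~\ref{s:gamma}, on Theorem~\ref{t:gamma}, depends only on Section~\ref{s:char}.

\section{Compressive and expansive characteristics}\label{s:char}

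Let $h$ be a Lipschitz potential of $u$, that is, $\partial_xh=u$ and $\partial_th=-f(u)$. We denote by $L$ the Legendre transform of $f$, and set
\begin{align*}
&f(v|v')=f(v)-f(v')-f'(v')(v-v')\ge\frac\alpha2(v-v')^2,\\
&\mathcal S_rk(x)=\min_{y\in\R}\Big\{k(y)+rL\Big(\frac{x-y}{r}\Big)\Big\}.
\end{align*}
If $k$ is Lipschitz with $k'\in I$ a.e., the minimizers satisfy $|x-y|\le Sr$. By mollification and Jensen's inequality, a Lipschitz function $H$ with $\partial_tH+f(\partial_xH)\le0$ a.e. satisfies
\begin{align}\label{eq:sub}
H(t,x)-H(s,y)\le(t-s)L\Big(\frac{x-y}{t-s}\Big)\qquad\text{for }s<t.
\end{align}
We quote two classical results.
\begin{itemize}
\item[(a)] The entropy solution with datum $u_0$ is $\bar u=\partial_x\bar h$, where $\bar h(t,\cdot)=\mathcal S_t[h(0,\cdot)]$ is the viscosity solution of $\partial_t\bar h+f(\partial_x\bar h)=0$. It takes values in $I$ and satisfies $D_xf'(\bar u(t,\cdot))\le1/t$ \cite{dafermos}. The formula for $\bar h$ is local: a Lipschitz viscosity solution with space derivative in $I$ obeys it at the tip of any backward cone of slope $S$ contained in its domain \cite{CrandallLions}.
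\item[(b)] If a bounded weak solution satisfies $\mu\le0$ in an open set, then it is an entropy solution there, and its potential is a viscosity solution \cite{panov,DOW04}.
\end{itemize}

Here is the main result of the section.

\begin{proposition}\label{p:char}
Let $u$ be a finite-entropy solution and $(t_0,x_0)\in[0,T]\times\R$. There is an $S$-Lipschitz generalized characteristic $\gamma\colon[0,T]\to\R$ with $\gamma(t_0)=x_0$, which is expansive on $[0,t_0]$ and compressive on $[t_0,T]$.
\end{proposition}

We first express the entropy production along a curve in terms of $h$. For a Lipschitz path $\gamma$, define
\begin{align*}
G_\gamma(t,v)&=\gamma'(t)v-\frac{d}{dt}h(t,\gamma(t))-f(v),\\
e_\gamma(t)&=\max_{v\in\R}G_\gamma(t,v)=L(\gamma'(t))-\frac{d}{dt}h(t,\gamma(t)).
\end{align*}

\begin{lemma}\label{l:curve}
We have $G_\gamma(t,u_\pm(t))=0$ for a.e. $t$. The restriction of $\mu$ to the graph of $\gamma$ is
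\begin{align*}
\Big(\int_{u_-(t)}^{u_+(t)}G_\gamma(t,v)\,dv\Big)\,dt.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:curve}]
For a.e. $y$, the derivative of $t\mapsto h(t,\gamma(t)+y)$ is $\gamma'u-f(u)$, evaluated at $(t,\gamma(t)+y)$. Integrate in $t$ and let $y\to0^\pm$ using \eqref{eq:ST}. This proves the first claim.

Next, test the definition of $\mu$ against $\psi(t)(1-|x-\gamma(t)|/\delta)_+$ and let $\delta\to0$. By \eqref{eq:ST}, the density of $\mu$ on the graph is
\begin{align*}
q(u_+)-q(u_-)-\gamma'\,(\eta(u_+)-\eta(u_-))=-\int_{u_-}^{u_+}v\,\partial_vG_\gamma(t,v)\,dv.
\end{align*}
An integration by parts concludes the proof.
\end{proof}

Since $G_\gamma(t,\cdot)$ is strictly concave, the following holds for a.e. $t$. If $u_-\neq u_+$, then $\gamma'=\sigma(u_-,u_+)$ and $e_\gamma>0$. If $u_-=u_+$, then $e_\gamma\ge0$, with equality exactly when $\gamma'=f'(u_\pm)$. Moreover the density of $\mu_+$ on the graph vanishes where $u_-\ge u_+$. For an expansive characteristic we obtain
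\begin{align}\label{eq:exp}
\{v\colon G_\gamma(t,v)\ge0\}=[u_-,u_+]\subset I,\qquad
\mu_+\lfloor\gamma=\Big(\int_\R(G_\gamma)_+\,dv\Big)dt.
\end{align}

The next lemma is a qualitative form of \cite[Proposition on $\|h-\bar h\|_\infty$]{LO}, for a general convex flux. Its proof uses the div-curl argument of \cite{tartar,DOW04}.

\begin{lemma}\label{l:step}
For each $\e>0$ there is $C_\e$, depending only on $\e$, $f$ and $I$, such that for $0<r\le t\le T$ and $x\in\R$,
\begin{align*}
\mathcal S_r[h(t-r,\cdot)](x)-h(t,x)\le\e r+C_\e\,\mu_+(Q),
\end{align*}
where $Q=(t-r,t)\times(x-(S+1)r,x+(S+1)r)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:step}]
Both sides scale like $r$, so we may assume $r=t=1$, $x=0$ and $h(1,0)=0$. The left-hand side is at most $L(0)+\max_I|f|$. If the lemma fails, there are therefore solutions $u_k$ with values in $I$ such that
\begin{align}\label{eq:contra}
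(\mu_k)_+(Q)\to0,\qquad \mathcal S_1[h_k(0,\cdot)](0)>\e.
\end{align}
The distributions $\mu_k$ are bounded in $W^{-1,\infty}(Q)$. Testing against nonnegative cutoffs shows that $(\mu_k)_-$ is locally bounded in mass. By Murat's lemma, $(\mu_k)$ is precompact in $H^{-1}_{loc}(Q)$. The div-curl lemma then shows that the Young measure $\nu$ of a subsequence satisfies, a.e. in $Q$,
\begin{align*}
\iint\big[(a-b)(q(a)-q(b))-(\eta(a)-\eta(b))(f(a)-f(b))\big]\,\nu(da)\,\nu(db)=0.
\end{align*}
The integrand is
\begin{align*}
(a-b)\int_b^a\Big(v-\frac{a+b}2\Big)f'(v)\,dv\ge\frac{\alpha}{12}(a-b)^4,
\end{align*}
so $\nu$ is a Dirac mass. Along a subsequence, $u_k\to u_\infty$ in $L^1(Q)$ and $h_k\to h_\infty$ uniformly on $\overline Q$. The limit is a weak solution with $\mu\le0$ in $Q$. By (b) and (a),
\begin{align*}
0=h_\infty(1,0)=\min_{|y|\le S}\{h_\infty(0,y)+L(-y)\}.
\end{align*}
This contradicts \eqref{eq:contra}.
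\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:char}]
We start with the interval $[0,t_0]$, assuming $t_0>0$. Let $r=t_0/n$ and $y_n=x_0$. For $k=n,\dots,1$, let $y_{k-1}$ be a minimizer in the definition of $\mathcal S_r[h((k-1)r,\cdot)](y_k)$. The polygonal path $\gamma_n$ through the points $(kr,y_k)$ is $S$-Lipschitz, so a subsequence converges uniformly to an $S$-Lipschitz path $\gamma$ with $\gamma(t_0)=x_0$.

Fix $0\le a<b\le t_0$ and grid times $a_n\to a$, $b_n\to b$. Summing Lemma~\ref{l:step} over the steps between $a_n$ and $b_n$ gives
\begin{align*}
\int_{a_n}^{b_n}L(\gamma_n')\,dt-\Big[h(t,\gamma_n(t))\Big]_{a_n}^{b_n}\le\e(b_n-a_n)+C_\e\,\mu_+(U_n),
\end{align*}
where $U_n$ is the union of the corresponding rectangles, which are disjoint. Any neighborhood of the graph of $\gamma|_{[a,b]}$ contains $U_n$ for large $n$. Since $L$ is convex, we may pass to the limit and obtain
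\begin{align*}
\int_a^be_\gamma\,dt\le\e(b-a)+C_\e\,\mu_+\big(\{(t,\gamma(t))\colon a\le t\le b\}\big).
\end{align*}
Differentiate this inequality using Lemma~\ref{l:curve}. At a.e. time where $u_-\ge u_+$, the density of $\mu_+$ on the graph is zero, so $e_\gamma\le\e$. As $\e$ is arbitrary, $e_\gamma=0$ at a.e. such time, which forces $u_-=u_+$ and $\gamma'=f'(u_\pm)$. At a.e. other time, $u_-<u_+$ and $\gamma'=\sigma(u_-,u_+)$. Thus $\gamma$ is an expansive characteristic.

For $[t_0,T]$, apply this construction to the finite-entropy solution $u(T-t,-x)$ at the point $(T-t_0,-x_0)$. This symmetry preserves speeds and exchanges left and right traces. It therefore turns expansive characteristics into compressive ones.
\end{proof}

\section{The sharp estimate for shocks}\label{s:shock}

The relative entropy and its flux are
\begin{align*}
\eta(v|a)=\frac{(v-a)^2}2,\qquad q(v;a)=\int_a^v(s-a)f'(s)\,ds.
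\end{align*}
They satisfy $|q(v;a)|\le S\eta(v|a)$ on $I\times I$. As in \cite{CL}, the dissipation at a shifted shock is
\begin{align*}
D(u_-,u_+;u_\ell,u_r)&=q(u_+;u_r)-q(u_-;u_\ell)\\
&\quad-\sigma(u_-,u_+)\big(\eta(u_+|u_r)-\eta(u_-|u_\ell)\big).
\end{align*}
We need only the entropic case of \cite[Proposition~2.1]{CL}, which rests on a formula of Serre and Vasseur \cite{SV}. We recall its proof.

\begin{lemma}\label{l:D}
If $u_-\ge u_+$ and $u_\ell\ge u_r$, then
\begin{align*}
D(u_-,u_+;u_\ell,u_r)\le-\frac\alpha{12}(u_\ell-u_r)\big[(u_\ell-u_-)^2+(u_r-u_+)^2\big].
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:D}]
Let $G(v)=f(u_+)+\sigma(u_-,u_+)(v-u_+)-f(v)$. This function is nonnegative exactly on $[u_+,u_-]$, and $|G(v)|\ge\frac\alpha2|(v-u_+)(v-u_-)|$. Integration by parts gives
\begin{align*}
D=\int_{u_r}^{u_\ell}G-\int_{u_+}^{u_-}G=-\int_\Delta|G|,
\end{align*}
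where $\Delta$ is the symmetric difference of $[u_r,u_\ell]$ and $[u_+,u_-]$. Set $d=u_\ell-u_r$, $\delta=u_--u_+$, $a=u_\ell-u_-$ and $b=u_r-u_+$. Then
\begin{align*}
\frac12\int_\Delta|(v-u_+)(v-u_-)|\,dv=\frac d8(a+b)^2+\frac{d+2\delta}{24}(a-b)^2\ge\frac d{12}(a^2+b^2),
\end{align*}
which proves the claim.
\end{proof}

Following Krupa and Vasseur \cite{KV} and \cite[\S4]{CL}, we compare $u$ with profiles made of nondecreasing pieces separated by downward jumps.

\begin{lemma}\label{l:profile}
Let $v_0\ge\dots\ge v_N$ be Lipschitz solutions of \eqref{eq:scl}, with values in $I$ and nondecreasing in $x$. Let $\gamma_1\le\dots\le\gamma_N$ be compressive characteristics of $u$ on $[0,T]$, any two of which coincide after their first meeting. Set $\tilde u=v_j$ on $\{\gamma_j(t)<x<\gamma_{j+1}(t)\}$, with $\gamma_0=-\infty$ and $\gamma_{N+1}=+\infty$. Then
\begin{align}\label{eq:profile}
\int_{-R}^R\eta(u|\tilde u)(t,x)\,dx\le\int_{-R-St}^{R+St}\eta(u|\tilde u)(0,x)\,dx+\mu_+(A_{R,t}).
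\end{align}
If $N=1$ and the graph of $\gamma_1|_{(0,t)}$ lies in $A_{R,t}$, the inequality remains true after adding $\int_0^tD(u_-,u_+;v_0,v_1)\,d\tau$, evaluated along $\gamma_1$, to its right-hand side.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:profile}]
Split $[0,T]$ at the finitely many meeting times. On each resulting open interval, distinct curves are disjoint. Between two curves, the chain rule for the Lipschitz function $v_j$ gives
\begin{align*}
\partial_t\eta(u|v_j)+\partial_xq(u;v_j)=\mu-f(u|v_j)\,\partial_xv_j\le\mu_+.
\end{align*}
By \eqref{eq:ST}, each distinct curve contributes to $\partial_t\eta(u|\tilde u)+\partial_xq(u;\tilde u)$ the measure $D(u_-,u_+;\tilde u_-,\tilde u_+)\,dt$. We have $u_-\ge u_+$ and $\tilde u_-\ge\tilde u_+$, so this measure is nonpositive by Lemma~\ref{l:D}.

Test the resulting inequality against $\varphi(|\xi|-R-S(t-\tau))$, where $\varphi\ge0$ is smooth, nonincreasing, equal to $1$ on $(-\infty,0]$ and zero near $+\infty$. The terms containing $\varphi'$ have the favorable sign because $|q|\le S\eta$. Use the time continuity of $u$ and $\tilde u$ to add up the intervals, and let $\varphi$ decrease to $\mathbf 1_{(-\infty,0]}$.
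\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:shock}]
Proposition~\ref{p:char} provides a compressive characteristic $\gamma$ with $\gamma(0)=0$. Lemma~\ref{l:profile} with $N=1$, $v_0=u_\ell$ and $v_1=u_r$ gives \eqref{eq:shock}. When $R=St$, the graph of $\gamma$ over $(0,t)$ lies in $A_{R,t}$, so we may keep the term $\int_0^tD\,d\tau$. Since $f'$ is $M$-Lipschitz on $I$,
\begin{align*}
\big(\gamma'-\sigma(u_\ell,u_r)\big)^2\le\frac{M^2}2\big[(u_\ell-u_-)^2+(u_r-u_+)^2\big].
\end{align*}
Together with Lemma~\ref{l:D}, this gives \eqref{eq:drift}.
\end{proof}

The same lemma shows that $u$ is always close in $L^2$ to a function satisfying Oleinik's inequality.

\begin{proposition}\label{p:oleinik}
For each $t\in(0,T]$ there is $\tilde u_t\colon\R\to I$ such that $D_xf'(\tilde u_t)\le1/t$ and
\begin{align*}
\int_{-R}^R|u(t,x)-\tilde u_t(x)|^2dx\le2\mu_+(A_{R,t})\qquad\text{for all }R>0.
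\end{align*}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:oleinik}]
Approximate $u_0$ in $L^2_{loc}$ by $I$-valued step functions with finitely many jumps, and replace their upward jumps by steep affine ramps. Each approximation has the form $a+b$. Here $a$ is Lipschitz and nondecreasing, and $b$ is a step function with values $b_0>\dots>b_N$ and jumps at $x_1<\dots<x_N$.

Let $v_j$ be the entropy solution whose datum is the projection of $a+b_j$ onto $I$. These data are ordered, Lipschitz and nondecreasing. The $v_j$ have the same properties, and $\partial_xf'(v_j)\le1/t$. Draw a compressive characteristic $\gamma_j$ from each point $(0,x_j)$. For $j=2,\dots,N$ successively, modify $\gamma_j$ so that it follows $\gamma_{j-1}$ after first meeting it.

Lemma~\ref{l:profile} now applies, with $\tilde u(0,\cdot)=a+b$. All jumps of $\tilde u(t,\cdot)$ are downward, so $D_xf'(\tilde u(t,\cdot))\le1/t$. In particular these functions are bounded in $BV_{loc}$, uniformly in the approximation. We conclude by extracting a limit in $L^2_{loc}$ and using \eqref{eq:profile}.
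\end{proof}

\section{The stability estimate for bounded initial data}\label{s:ent}

Let $w=\bar h-h$, with $\bar h$ as in (a). By \eqref{eq:sub} this Lipschitz function is nonnegative, and
\begin{align*}
w(0,\cdot)=0,\qquad\partial_xw=\bar u-u,\qquad\partial_tw=f(u)-f(\bar u).
\end{align*}
We first estimate $w$, using expansive characteristics.

\begin{proposition}\label{p:w}
For all $t\in(0,T]$ and $R>0$,
\begin{align}
\int_{-R}^Rw(t,x)\,dx&\le M\int_{A_{R,t}}(t-\tau)\,\mu_+(d\tau,d\xi),\label{eq:w1}\\
\max_{|x|\le R}w(t,x)^3&\le\frac{9M}{32}\,t\,\mu_+(A_{R,t})^2.\label{eq:winf}
\end{align}
\end{proposition}

\begin{remark}
For Burgers' equation, $u=a\operatorname{sign}x$ and $R\ge at$, both inequalities are equalities. Only \eqref{eq:w1} is used below. Estimate \eqref{eq:winf} gives the optimal exponent $2/3$ for $\|h-\bar h\|_\infty$. The exponent obtained in \cite{LO}, for the corresponding problem in a square, is $1/8$.
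\end{remark}

\begin{proof}[Proof of Proposition~\ref{p:w}]
Let $(x_i)$ be dense in $[-R,R]$, and let $\gamma_i$ be an expansive characteristic on $[0,t]$ ending at $x_i$. Its graph over $(0,t)$ lies in $A_{R,t}$. For $0\le\tau<t$ and $x\in\R$, put
\begin{align*}
&p_i=\frac{x-\gamma_i(\tau)}{t-\tau},\qquad v_i(\tau,x)=L'(p_i),\\
&\Psi_i(\tau,x)=h(\tau,\gamma_i(\tau))+(t-\tau)L(p_i).
\end{align*}
Since $p_iL'(p_i)-L(p_i)=f(v_i)$, differentiation gives
\begin{align}\label{eq:Psi}
\partial_\tau\Psi_i(\tau,x)=-G_{\gamma_i}(\tau,v_i(\tau,x))\qquad\text{for a.e. }\tau.
\end{align}
To count each part of the curves only once, define
\begin{align*}
B_i&=\{\tau\in(0,t)\colon\gamma_i(\tau)\neq\gamma_j(\tau)\text{ for all }j<i\},\\
W(x)&=\sum_i\int_{B_i}\big(G_{\gamma_i}(\tau,v_i(\tau,x))\big)_+\,d\tau.
\end{align*}
At a.e. time where $\gamma_i=\gamma_j$, we have $G_{\gamma_i}=G_{\gamma_j}$ and $v_i=v_j$. Hence \eqref{eq:Psi} and the formula for $\bar h$ imply
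\begin{align*}
\bar h(t,x)\le\Psi_i(0,x)\le\Psi_i(\tau,x)+W(x)\qquad\text{for all }i\text{ and all }\tau<t.
\end{align*}
Given $x\in[-R,R]$, let $\tau\to t$ and choose $i=i(\tau)$ with $|x_i-x|\le t-\tau$. Then $|p_i|\le S+1$, so $\Psi_i(\tau,x)\to h(t,x)$. Thus $w(t,x)\le W(x)$.

To integrate $W$ we change variables by $x=\gamma_i(\tau)+(t-\tau)f'(v)$. Using \eqref{eq:exp},
\begin{align*}
\int_\R W\,dx&=\sum_i\int_{B_i}(t-\tau)\int_I(G_{\gamma_i})_+\,f''(v)\,dv\,d\tau\\
&\le M\int_{A_{R,t}}(t-\tau)\,\mu_+(d\tau,d\xi),
\end{align*}
because the graphs of the $\gamma_i|_{B_i}$ are disjoint. This is \eqref{eq:w1}.

For \eqref{eq:winf}, let $\gamma$ be an expansive characteristic ending at $(t,x)$. Jensen's inequality gives $\bar h(t,x)\le h(0,\gamma(0))+\int_0^tL(\gamma')\,d\tau$, that is, $w(t,x)\le\int_0^te_\gamma\,d\tau$. If $G_\gamma(\tau,\cdot)$ is maximal at $v_*$, then $G_\gamma\ge e_\gamma-\frac M2(v-v_*)^2$ on $[u_-,u_+]$. As $G_\gamma$ vanishes at $u_\pm$, this parabola is nonpositive outside that interval. Therefore
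\begin{align*}
\int_\R(G_\gamma)_+\,dv\ge\frac43\sqrt{\frac2M}\;e_\gamma^{3/2}.
\end{align*}
H\"older's inequality and \eqref{eq:exp} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ent}]
\textit{Proof of \eqref{eq:L2}.} For $0<\tau\le t$ set
\begin{align*}
&R_\tau=R+S(t-\tau),\qquad J_\tau=(-R_\tau,R_\tau),\\
&m(\tau)=\mu_+(A_{R_\tau,\tau}),\qquad Y(\tau)=\int_{J_\tau}w(\tau,x)\,dx.
\end{align*}
The set $A_{R_\tau,\tau}$ is the part of $A_{R,t}$ before time $\tau$. The function $Y$ is Lipschitz, $Y(0^+)=0$, and $0\le Y(\tau)\le M\tau m(\tau)$ by \eqref{eq:w1}.

Let $\tilde u=\tilde u_\tau$ be given by Proposition~\ref{p:oleinik}, and write $b=w(\tau,R_\tau)+w(\tau,-R_\tau)$. For a.e. $\tau$ we have
\begin{align*}
&f(u|\tilde u)-f(\bar u|\tilde u)=\partial_\tau w+f'(\tilde u)\,\partial_xw\qquad\text{a.e. in }J_\tau,\\
&\int_{J_\tau}\partial_\tau w\,dx=Y'(\tau)+Sb.
\end{align*}
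Since $w\ge0$, $|f'(\tilde u)|\le S$ and $D_xf'(\tilde u)\le1/\tau$, integration by parts gives
\begin{align*}
\int_{J_\tau}f'(\tilde u)\,\partial_xw\,dx\ge-Sb-\frac{Y(\tau)}\tau.
\end{align*}
Combining these relations with $f(u|\tilde u)\le\frac M2|u-\tilde u|^2$ and Proposition~\ref{p:oleinik}, we find
\begin{align*}
\frac\alpha2\int_{J_\tau}|\bar u-\tilde u|^2dx
\le\int_{J_\tau}f(u|\tilde u)\,dx+\frac{Y(\tau)}\tau-Y'(\tau)
\le2Mm(\tau)-Y'(\tau).
\end{align*}
We eliminate $\tilde u$ using $|u-\bar u|^2\le2|u-\tilde u|^2+2|\bar u-\tilde u|^2$:
\begin{align*}
\int_{J_\tau}|u-\bar u|^2dx\le\Big(4+8\frac M\alpha\Big)m(\tau)-\frac4\alpha Y'(\tau).
\end{align*}
Now integrate over $(0,t)$. Since $Y(t)\ge0$, $M\ge\alpha$ and $\int_0^tm(\tau)\,d\tau=\int_{A_{R,t}}(t-\tau)\,d\mu_+$, we obtain \eqref{eq:L2}.

\medskip
\noindent\textit{Proof of \eqref{eq:L1}.} Write $m=\mu_+(A_{R,t})$ and $\Lambda=R+St$. We may assume $m>0$, since otherwise $w(t,\cdot)=0$ on $[-R,R]$. At time $t$, decompose
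\begin{align*}
u-\bar u=z_1+z_2,\qquad z_1=u-\tilde u_t,\qquad z_2=\tilde u_t-\bar u.
\end{align*}
On $(-R,R)$ we have $\|z_1\|_{L^1}\le2\sqrt{Rm}$. By the one-sided bounds, the variations of $f'(\tilde u_t)$ and $f'(\bar u)$ on this interval are at most $4R/t+2S$. Hence that of $z_2$ is at most $8\Lambda/(\alpha t)$.

Cut $(-R,R)$ into equal intervals of length $r$. On one of them, $J$, let $\varphi$ be the tent function of integral $1$, so that $\varphi\le2/r$ and $|\varphi'|=4/r^2$. Using $z_2=-\partial_xw-z_1$,
\begin{align*}
\|z_2\|_{L^1(J)}&\le r|Dz_2|(J)+r\Big|\int_Jz_2\varphi\,dx\Big|\\
&\le r|Dz_2|(J)+\frac4r\int_Jw\,dx+2\|z_1\|_{L^1(J)}.
\end{align*}
Summing over $J$ and applying \eqref{eq:w1}, we get
\begin{align*}
\|u-\bar u\|_{L^1(-R,R)}\le6\sqrt{Rm}+\frac{8\Lambda r}{\alpha t}+\frac{4Mtm}r.
\end{align*}
Let $r_*=t\sqrt{\alpha Mm/\Lambda}$. If $r_*\le2R$ we can take $r\in[r_*/2,r_*]$, and \eqref{eq:L1} follows. Otherwise the left-hand side is at most $2R|I|\le2Sr_*/\alpha\le2\sqrt{M\Lambda m/\alpha}$.
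\end{proof}

\section{The upper bound for $E_\e$}\label{s:gamma}

We construct potentials $h_\e$ that solve a forced viscous equation. The forcing pushes $h_\e$ down along finitely many segments, and it is switched off wherever $h_\e$ falls too far below $h$.

\begin{proof}[Proof of Theorem~\ref{t:gamma}]
A parameter $\kappa\in(0,1)$ is fixed until the last step.

\medskip
\noindent\textbf{Step 1: a forest of characteristics.}
Let $P$ be a finite $\kappa$-dense subset of $(0,T]\times[-1/\kappa,1/\kappa]$. From each point of $P$ in turn, draw an expansive characteristic backward to time $0$. As soon as it meets a curve drawn earlier, let it follow that curve. Two curves that meet then agree at all earlier times.

Choose a partition of $[0,T]$ containing the times of the points of $P$ and the merging times. Take it so fine that, on each of its intervals, $h$ oscillates by at most $\kappa$ along any $S$-Lipschitz path. The union $\Gamma$ of the graphs splits into finitely many arcs $\gamma_j\colon[a_j,b_j]\to\R$. Each arc lies over one interval of the partition, and the arcs are disjoint except at their endpoints. Each point of $P$ is joined to $\{t=0\}$ by a chain of arcs.

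\medskip
\noindent\textbf{Step 2: straightening the arcs.}
Let $y_j$ and $\lambda_j$ be the affine functions that agree at $a_j$ and $b_j$ with $\gamma_j$ and with $h(\cdot,\gamma_j(\cdot))$ respectively. Denote their slopes by $\sigma_j$ and $c_j$. By the choice of the partition,
\begin{align}\label{eq:lambda}
|\lambda_j(t)-h(t,y_j(t))|\le\kappa\qquad\text{on }[a_j,b_j].
\end{align}
The function $G_j(v)=\sigma_jv-c_j-f(v)$ is the average of $G_{\gamma_j}(t,v)$ over $t\in[a_j,b_j]$. By \eqref{eq:exp} it is negative outside $I$, and by Jensen's inequality straightening does not increase the cost:
\begin{align}\label{eq:jensen}
\sum_j(b_j-a_j)\int_\R(G_j)_+\,dv\le\mu_+(\Gamma)\le\|\mu_+\|.
\end{align}

Call $j$ \emph{active} if $\max G_j=L(\sigma_j)-c_j$ is positive. In that case $G_j$ has two simple zeros $v_j^-<v_j^+$ in $I$, and $\max G_j\le M|I|^2/8$. Let $U_j$ be an increasing solution of
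\begin{align*}
U_j'=G_j(U_j),\qquad U_j(\pm\infty)=v_j^\pm.
\end{align*}
The derivative $U_j'$ is positive and decays exponentially, and its first three derivatives are bounded by multiples of $U_j'$. Set
\begin{align*}
V_j(t,x)=2\,U_j'\Big(\frac{x-y_j(t)}\e\Big)\mathbf 1_{a_j<t<b_j},\qquad
V=\Big(\sum_{j\text{ active}}V_j^2\Big)^{1/2}.
\end{align*}
Since $\int_\R(U_j')^2=\int_\R(G_j)_+$, inequality \eqref{eq:jensen} gives
\begin{align}\label{eq:cost}
\frac1\e\int_0^T\!\!\int_\R V^2\,dx\,dt\le4\mu_+(\Gamma).
\end{align}

\medskip
\noindent\textbf{Step 3: the forced equation.}
Choose $K$, depending only on $f$ and $I$, such that $I\subset[-K,K]$ and
\begin{align}\label{eq:K}
f(v|v')\ge M|I|^2/4\qquad\text{whenever }|v|\ge K\text{ and }v'\in I.
\end{align}
Let $\theta,\chi\colon\R\to[0,1]$ be smooth functions with
\begin{align*}
&\theta=1\text{ on }[-K,K],&&\theta=0\text{ outside }(-K-1,K+1),\\
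&\chi=1\text{ on }[-2\kappa,\infty),&&\chi=0\text{ on }(-\infty,-3\kappa].
\end{align*}
Let $k_\e$ be the mollification of $h$ in the variable $x$ at scale $\sqrt\e$. We solve
\begin{align}\label{eq:forced}
&\partial_th_\e+f(\partial_xh_\e)-\e\partial_x^2h_\e=g_\e,\qquad h_\e(0,\cdot)=k_\e(0,\cdot),\\
&\text{where }\ g_\e=-V\,\chi(h_\e-k_\e)\,\theta(\partial_xh_\e).\nonumber
\end{align}
To do so, first modify $f$ outside $[-K-1,K+1]$ to make it globally Lipschitz. Then \eqref{eq:forced} is a semilinear heat equation for $h_\e-k_\e(0,\cdot)$, with a globally Lipschitz nonlinearity. Duhamel's formula gives a solution in $C([0,T];C_b^1(\R))$. By parabolic regularity, $h_\e$ and $u_\e:=\partial_xh_\e$ are classical solutions of their equations between the times of the partition.

Where $|u_\e|>K+1$ the forcing vanishes, and $u_\e$ solves the unforced viscous conservation law. The maximum principle yields $|u_\e|\le K+1$, so the modification of $f$ plays no role. Differentiating \eqref{eq:forced} in $x$ and using $|g_\e|\le V$ and \eqref{eq:cost}, we obtain
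\begin{align}\label{eq:energy}
E_\e(u_\e)=\frac1\e\int_0^T\!\!\int_\R g_\e^2\,dx\,dt\le4\mu_+(\Gamma)\le4\|\mu_+\|.
\end{align}

Convolving \eqref{eq:forced} in $x$ at scale $\e$ shows that
\begin{align*}
|h_\e(t,x)-h_\e(s,x)|\le C_\kappa(|t-s|+\e).
\end{align*}
Every sequence $\e\to0$ therefore has a subsequence along which $h_\e$ converges locally uniformly to a function $H$, with $H(0,\cdot)=h(0,\cdot)$. By \eqref{eq:energy}, $g_\e\to0$ in $L^2$, so $-\partial_tH$ is the weak limit of $f(u_\e)$. Consequently the Lipschitz constant of $H$ is bounded independently of $\kappa$. By convexity $\partial_tH+f(\partial_xH)\le0$ a.e., so $H$ satisfies \eqref{eq:sub}. In the next two steps we work along such a subsequence.

\medskip
\noindent\textbf{Step 4: $H\ge h-3\kappa$.}
Jensen's inequality and the bound $|\partial_x^2k_\e|\le C/\sqrt\e$ give
\begin{align*}
\partial_tk_\e+f(\partial_xk_\e)-\e\partial_x^2k_\e\le C\sqrt\e.
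\end{align*}
The function $Z=k_\e-h_\e-3\kappa-C\sqrt\e\,t$ is bounded, and negative at $t=0$. Where $Z>0$ we have $g_\e=0$, hence
\begin{align*}
\partial_tZ+\sigma(\partial_xk_\e,u_\e)\,\partial_xZ-\e\partial_x^2Z\le0.
\end{align*}
By the maximum principle $Z\le0$. Letting $\e\to0$ proves the claim.

\medskip
\noindent\textbf{Step 5: $H\le h$ on $P$.}
Fix an arc $j$ and set $Y(t)=H(t,y_j(t))-\lambda_j(t)$. We show that
\begin{align}\label{eq:mono}
Y(b)\le Y(a)\qquad\text{if }[a,b]\subset(a_j,b_j)\text{ and }Y>0\text{ on }[a,b].
\end{align}
By continuity of $Y$, this implies that $Y(b_j)\le0$ whenever $Y(a_j)\le0$. The inequality $H\le h$ then propagates from $\{t=0\}$ along the chains of arcs to all points of $P$.

If $j$ is not active, then $L(\sigma_j)\le c_j$ and \eqref{eq:mono} follows from \eqref{eq:sub}. Assume that $j$ is active. By \eqref{eq:lambda}, $H-h>-\kappa$ on the graph of $y_j|_{[a,b]}$. There is thus $\delta>0$ such that, for all small $\e$,
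\begin{align}\label{eq:chi}
\chi(h_\e-k_\e)=1\qquad\text{for }t\in[a,b]\text{ and }|x-y_j(t)|\le\delta.
\end{align}
Write $U$ and $U'$ for $U_j$ and $U_j'$ evaluated at $(x-y_j(t))/\e$. The function
\begin{align*}
p_\e(t,x)=\frac{U'}{\e(v_j^+-v_j^-)}
\end{align*}
is a probability density in $x$, and it satisfies
\begin{align*}
\partial_tp_\e=-\sigma_j\partial_xp_\e,\qquad\e\partial_xp_\e=(\sigma_j-f'(U))\,p_\e.
\end{align*}
Integrating \eqref{eq:forced} against $p_\e$, we get
\begin{align*}
\frac d{dt}\int h_\e p_\e\,dx&=\int\big(f'(U)u_\e-f(u_\e)+g_\e\big)\,p_\e\,dx\\
&=\int\big(f'(U)U-f(U)-f(u_\e|U)+g_\e\big)\,p_\e\,dx.
\end{align*}
Since $V\ge V_j$ and $0\le\chi,\theta\le1$,
\begin{align*}
g_\e\le-V_j+V_j(1-\theta)+V_j(1-\chi).
\end{align*}
We have $V_j=2G_j(U)\le M|I|^2/4$, so \eqref{eq:K} gives $V_j(1-\theta(u_\e))\le f(u_\e|U)$. By \eqref{eq:chi}, $\int V_j(1-\chi)p_\e\,dx\to0$ uniformly on $[a,b]$. The change of variable $v=U$ therefore yields
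\begin{align*}
\frac d{dt}\int h_\e p_\e\,dx\le\frac1{v_j^+-v_j^-}\int_{v_j^-}^{v_j^+}\big(vf'(v)-f(v)-2G_j(v)\big)\,dv+o(1).
\end{align*}
The integrand equals $c_j-(vG_j(v))'$, and $G_j(v_j^\pm)=0$. Hence the right-hand side is $c_j+o(1)$. Finally $\int h_\e p_\e\,dx\to H(t,y_j(t))$, because $|\partial_xh_\e|\le K+1$ and $p_\e$ concentrates at scale $\e$. Integrating over $[a,b]$ proves \eqref{eq:mono}.

\medskip
\noindent\textbf{Step 6: conclusion.}
The set $P$ is $\kappa$-dense, and the Lipschitz constants of $H$ and $h$ are bounded independently of $\kappa$. Steps 4 and 5 thus give
\begin{align*}
|H-h|\le C\kappa\qquad\text{on }[0,T]\times[-1/\kappa,1/\kappa],
\end{align*}
for every subsequential limit $H$, with $C$ independent of $\kappa$. Letting $\kappa=\kappa(\e)$ tend to $0$ slowly enough, we obtain $h_\e\to h$ locally uniformly. The bounds \eqref{eq:energy} and $|u_\e|\le K+1$ still hold, and $u_\e(0,\cdot)$ is a mollification of $u_0$.

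It remains to prove strong convergence. We have $u_\e\rightharpoonup u$, and
\begin{align*}
f(u_\e)=g_\e+\e\partial_xu_\e-\partial_th_\e\rightharpoonup f(u).
\end{align*}
Both limits hold in distributions, hence weakly-$*$ in $L^\infty$. Therefore $f(u_\e|u)\rightharpoonup0$. As $f(u_\e|u)\ge\frac\alpha2|u_\e-u|^2$, we conclude that $u_\e\to u$ in $L^2_{loc}([0,T]\times\R)$.
\end{proof}

\begin{remark}
The rectifiability of $\mu$ was not used. In fact, if $\kappa$ runs through a sequence in Step 6, then \eqref{eq:energy} and Remark~\ref{r:liminf} show that $\mu_+$ is concentrated on countably many expansive characteristics, in agreement with Marconi's theorem \cite{marconi}.
\end{remark}

\end{document}
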